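\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection} \nc{\on}{\operatorname} \nc{\ul}{\underline}
\nc{\C}{\mathbb C} \nc{\BV}{\mathbb V} \nc{\bD}{\mathbf D}
\nc{\CA}{\mathcal A} \nc{\CB}{\mathcal B} \nc{\CC}{\mathcal C}
\nc{\CE}{\mathcal E} \nc{\CF}{\mathcal F} \nc{\CJ}{\mathcal J}
\nc{\CL}{\mathcal L} \nc{\CM}{\mathcal M} \nc{\CO}{\mathcal O}
\nc{\CP}{\mathcal P} \nc{\CQ}{\mathcal Q} \nc{\CT}{\mathcal T}
\nc{\CX}{\mathcal X} \nc{\CY}{\mathcal Y} \nc{\CZ}{\mathcal Z}
\nc{\fg}{\mathfrak g} \nc{\fp}{\mathfrak p} \nc{\fz}{\mathfrak z}
\nc{\fD}{\mathfrak D} \nc{\hg}{\widehat{\mathfrak g}}
\nc{\cG}{{\check G}} \nc{\cg}{{\check{\mathfrak g}}} \nc{\pp}{(\!(t)\!)}
\nc{\LS}{\mathrm{LS}} \nc{\Op}{\mathrm{Op}} \nc{\Conn}{\mathrm{Conn}}
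\nc{\KL}{\mathrm{KL}} \nc{\Iw}{\mathrm{Iw}} \nc{\crit}{\mathrm{crit}}
\nc{\un}{\mathrm{unip}} \nc{\pol}{\mathrm{pol}}
\nc{\QCoh}{\on{QCoh}} \nc{\Sh}{\on{Sh}} \nc{\Hom}{\on{Hom}}
\nc{\Ext}{\on{Ext}} \nc{\End}{\on{End}} \nc{\Ind}{\on{Ind}}
\nc{\Sym}{\on{Sym}} \nc{\Spec}{\on{Spec}} \nc{\Vect}{\on{Vect}}
\nc{\Lie}{\on{Lie}}

\begin{document}

\title{Spectral decomposition of categorical representations of loop groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a complex semisimple group. The local geometric Langlands
program predicts that every category with an action of $G\pp$ fibers over
the stack of $\cG$-local systems on the punctured disc. We prove this, with
no restriction on the ramification. Namely, we construct a monoidal functor
from quasi-coherent sheaves on this stack to the center of the category of
D-modules on $G\pp$. On global sections the resulting action is given by
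the center of the affine Kac-Moody algebra at the critical level. As an
application, we characterize the part of a category that is generated by
its Iwahori-equivariant objects in terms of Langlands parameters.
\end{abstract}

\maketitle

\section*{Introduction}

\ssec{}
One half of the local Langlands correspondence attaches a parameter to each
irreducible representation of a $p$-adic group. In the work of Fargues and
Scholze \cite{FS} this assignment takes the form of a \emph{spectral
action}, that is, an action of sheaves on the stack of parameters.

Now let $G$ be a connected semisimple complex group with Langlands dual
$\cG$. In the geometric theory, representations are replaced by
\emph{$G\pp$-categories}, which are categories with an action of D-modules
on the loop group. Parameters are replaced by $\cG$-bundles with a
connection on the punctured disc, with a pole of arbitrary order. Let $\LS$
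be their moduli stack. Beilinson \cite{Bei}, for Kac-Moody modules, and
Frenkel and Gaitsgory \cite{FG1,FG4}, in general, proposed that
$G\pp$-categories should fiber over $\LS$.

\ssec{}
For a torus the analogous statement is Beilinson's geometric class field
theory. For non-abelian groups, the geometric Satake equivalence and the
theorems of \cite{AB,Bez} describe what happens over the local systems with
regular singularity and unipotent monodromy.

Further evidence comes from the affine Kac-Moody algebra $\hg_\crit$ of
critical level. Its center is the algebra of functions on the space $\Op$
of opers \cite{FF}, and there is a forgetful map $\pi:\Op\to\LS$. So the
category of $\hg_\crit$-modules does fiber over $\LS$. The localization
conjecture of Frenkel and Gaitsgory says that over the regular opers this
structure agrees with the one given by Hecke functors on the affine
Grassmannian. It was proved for Iwahori-monodromic objects in \cite{FG3},
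in rank one in \cite{R2}, and in general by Raskin and Yang \cite{RY}.

Less is known about irregular singularities. Yang \cite{Y1} constructed a
filtration by depth on every $G\pp$-category, which corresponds to the
filtration of $\LS$ by slope. A finer analysis by means of twisted Levi
subgroups is announced in \cite{Y2}. An approach through factorization
module categories, for local systems with restricted variation, is
developed in \cite{Bo,CFGY}. To our knowledge, a spectral action of the
whole of $\QCoh(\LS)$ has not been constructed for any non-abelian group.

\ssec{}
In this paper we construct it. Let $\bD$ be the monoidal DG category of
critically twisted D-modules on $G\pp$, and $Z(\bD)$ its center. Our main
result, Theorem~\ref{main}, provides a continuous monoidal functor
$$\Phi:\QCoh(\LS)\to Z(\bD).$$
Thus $\QCoh(\LS)$ acts on every $G\pp$-category, and every equivariant
functor is linear for these actions. The functor $\Phi$ is tied to the
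critical level by the formula
\begin{equation}\label{formula}
\Gamma(\Phi(\CE)\star\CF)\simeq\pi^*\CE\otimes\Gamma(\CF),\qquad \CF\in\bD,
\end{equation}
in which global sections are regarded as modules over the center of
$\hg_\crit$.

\ssec{}
The idea of the proof is to use \eqref{formula} as a definition. A D-module
on $G\pp$ is a module $N$ over the vertex algebra $\fD$ of chiral
differential operators on $G$. The algebra $\hg_\crit$ obviously acts on
$\pi^*\CE\otimes N$. The problem is to make the functions on $G\pp$ act,
since they do not commute with the center.

Think of a vertex operator at the point $z$ as a map from $\fD\otimes N$,
placed at the points $z$ and $0$, to $N$, placed on a circle around both.
The center then acts through opers with two singular points. Since $\fD$ is
integrable with respect to $G[[t]]$, the singularity at $z$ is only
apparent: the local system extends across it. So a vertex operator changes
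the oper but not the local system, and it survives tensoring by $\CE$.

For flat $\CE$ this already defines a $\fD$-module. To treat complexes we
embed $\fD$-modules into a larger abelian category $\CB$, in which the
insertion points are part of the data, and on which $\QCoh(\LS)$ acts for
formal reasons. We then prove that the embedding preserves all Ext groups.
A last step, which concerns only the geometry of $\LS$, removes a
boundedness condition on $\CE$.

\ssec{}
Several of the ingredients have precedents. The finite-dimensional analogue
of $\Phi$ is the quantum Ng\^o action of Ben-Zvi and Gunningham \cite{BZG}.
Opers with apparent singularities are used in the construction of the
global unramified spectral action, see \cite{Ga}. Families of local systems
that are singular at one point and regular at several moving points appear
in \cite{A+,Bo}. The category $\CB$ is built from the chiral tensor product
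of \cite{BD}, and Proposition~\ref{free} adapts the computation there of
the chiral homology of an enveloping algebra. The compact generation of
$\QCoh(\LS)$ is due to Raskin \cite{R1}; we include a short proof. The
resolution by parahoric subgroups in Sect.~\ref{parahoric} is modeled on
\cite{BKV}.

We treat only the direction from $G\pp$-categories to parameters, and do
not assert an equivalence of 2-categories. Nor do we compare $\Phi$ with
the chiral Hecke algebra of \cite{Bei} or with global Hecke functors.

\ssec{Contents}
The main theorem is stated in Sect.~\ref{statement}, and its corollaries
are collected in Sect.~\ref{corol}. Sect.~\ref{several} introduces the
category $\CB$. In Sect.~\ref{proof} we deduce the main theorem from
Theorem~\ref{ext}, which is proved in Sect.~\ref{proof ext}, and from two
facts about $\LS$, which are proved in the Appendix.

\section{The spectral action}\label{statement}

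\ssec{Recollections}
We work over $\C$, use cohomological gradings, and fix the coordinate $t$.
Let $K_r\subset G[[t]]$ be the $r$-th congruence subgroup. The category
$\bD$ is the colimit of the DG categories of critically twisted D-modules
on $G\pp/K_r$. A $G\pp$-category is a cocomplete DG category with a left
action of $\bD$.

Put $G'=G\times G$, and let $\hg'$ be its affine algebra of critical level.
The center $Z(\bD)$ is the category of continuous $G'\pp$-equivariant
endofunctors of $\bD$. It acts on every $G\pp$-category
$\CC=\bD\otimes_{\bD}\CC$, functorially in $\CC$.

Let $\fD=\Ind_{\fg[[t]]}^{\hg_\crit}\CO(G[[t]])$ be the vertex algebra of
chiral differential operators \cite{AG}. It contains commuting left and
right currents of critical level, which make it a $G'[[t]]$-integrable
$\hg'$-module. Let $\CA$ be the abelian category of $\fD$-modules. By
\cite{AG}, global sections identify D-modules on $G\pp/K_r$ with the
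$\fD$-modules that are integrable for the right copy of $K_r$. Hence $\bD$
has a t-structure with heart $\CA$, and $\bD^+=D^+(\CA)$. The compact
objects of $\bD$ are the bounded complexes with finitely generated
cohomology. The group $G'\pp$ acts by twisting modules.

\ssec{Local systems}
Let $\Conn=\cg\pp dt$ be the ind-scheme of connections on the trivial
$\cG$-bundle on the punctured disc. Put
$$\LS=\Conn/\cG\pp,\qquad \CQ=\QCoh(\LS).$$
We shall also meet families of local systems whose bundles are not visibly
trivial. They are handled by the following lemma, proved in
Sect.~\ref{proof descent}.

\begin{lem}\label{descent}
Let $R$ be a commutative algebra, and fix a $\cG$-bundle on $\Spec R\pp$.
The sieve of DG $R$-algebras over which it becomes trivial satisfies
descent for $\QCoh$, and does so after any base change.
\end{lem}

Thus $\CQ$ does not change if we add to $\LS$ all local systems whose
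bundles have this property. In Sects.~\ref{several} and \ref{proof} we
enlarge $\LS$ in this way. For affine schemes $S,S'$ over $\LS$, the
derived fiber product $S\times_{\LS}S'$ is ind-affine. Indeed, it is the
locus of horizontal sections in the loop space of a smooth affine scheme,
namely, the scheme of isomorphisms between two bundles.

For an ind-affine ind-scheme $\CZ=\varinjlim Z_a$, let $\Sh(\CZ)$ be the
colimit of the DG categories $\QCoh(Z_a)$ under direct images. It is a
module over $\QCoh(\CZ)$ and has a t-structure. The heart consists of the
discrete modules over the topological algebra of functions on the classical
truncation of $\CZ$. We call these \emph{sheaves} on $\CZ$.

\ssec{The statement of the main result}
We write opers in the canonical form
$$d+\Bigl(p_{-1}+\sum_av_a(t)p_a\Bigr)dt,$$
where $p_{-1}+\on{span}(p_a)$ is a Kostant slice in $\cg$. This realizes
$\Op$ inside $\Conn$ and defines $\pi:\Op\to\LS$. By \cite{FF}, the center
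makes every discrete $\hg_\crit$-module a sheaf on $\Op$. Using the left
currents, we obtain a continuous t-exact functor
$\Gamma:\bD\to\Sh(\Op)$, which is conservative on $\bD^+$.

\begin{thm}\label{main}
There exists a continuous monoidal functor $\Phi:\QCoh(\LS)\to Z(\bD)$ for
which $\Gamma$ is $\QCoh(\LS)$-linear, where $\QCoh(\LS)$ acts on
$\Sh(\Op)$ through $\pi^*$.
\end{thm}

The construction gives a little more. Say that a complex on an affine
scheme has \emph{Tor-dimension $\leq a$} if its tensor product with any
module lies in degrees $\geq-a$. Let $\CQ^\flat\subset\CQ$ consist of the
objects that have finite Tor-dimension on each of the schemes
$t^{-m}\cg[[t]]dt$. Then $\Phi(\CE)\star\CF$ is bounded below whenever
$\CE\in\CQ^\flat$ and $\CF\in\bD^+$ is left $K_r$-equivariant for some $r$.

\section{Corollaries of the main theorem}\label{corol}

\ssec{Fibers}
Suppose that $G$ is simply connected and $\kappa$ is an integral level.
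Then $\kappa-\kappa_\crit$ integrates to a central extension of $G\pp$, so
the monoidal category of $\kappa$-twisted D-modules is equivalent to $\bD$.
Hence Theorem~\ref{main} gives:

\begin{cor}
Every $G\pp$-category carries a commuting action of $\QCoh(\LS)$, and every
continuous equivariant functor is $\QCoh(\LS)$-linear. For simply connected
$G$ this holds at every integral level $\kappa$. In particular, it applies
to the DG category of $\hg_\kappa$-modules.
\end{cor}

So a $G\pp$-category $\CC$ has a fiber $\CC_\sigma=\CC\otimes_\CQ\Vect$ at
each $\sigma\in\LS(\C)$, which is again a $G\pp$-category. All parameters
occur:

\begin{cor}
The category $\bD_\sigma$ is non-zero for every $\sigma\in\LS(\C)$.
\end{cor}

\begin{proof}
By \cite{FZ}, $\sigma=\pi(\chi)$ for an oper $\chi$. The module
$\BV_r=\Ind_{\Lie K_r}^{\hg_\crit}\C$ is a free sheaf on an affine subspace
$\Op_r\subset\Op$, and these subspaces exhaust $\Op$, see \cite{FG1},
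Sect.~7. Choose $r$ with $\chi\in\Op_r$, and write
$\Op=\Op_r\times\mathbb A^\infty$. Take the $*$-fiber at $\chi$ along the
first factor and the $!$-fiber at $0$ along the second. Composing with
$\Gamma$, we get a continuous $\CQ$-linear functor $\bD\to\Vect$, which
factors through $\bD_\sigma$.

The module $\Gamma(\delta_{K_r})$ is a union of successive extensions of
$\BV_r$. So its $*$-fiber is a non-zero sheaf on $\mathbb A^\infty$
supported at $0$, and such a sheaf has a non-zero $!$-fiber.
\end{proof}

\ssec{Unipotent parameters}
Call a local system \emph{unipotent} if it has a lattice on which the
connection has a simple pole with nilpotent residue. The affine
Grassmannian is ind-proper, so the unipotent locus in an affine scheme over
$\Conn$ is a union of finitely presented closed subsets. Local cohomology
with support in this locus defines an idempotent $\CO_\un\to\CO$ of
Tor-dimension $\leq0$. Put $e=\Phi(\CO_\un)$. For a $G\pp$-category $\CC$
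we obtain a full subcategory $\CC_\un=e\star\CC$. Let $\Iw\subset G[[t]]$
be the Iwahori subgroup, and $\Iw^0$ its unipotent radical.

\begin{cor}\label{unip}
$\CC_\un$ is the smallest cocomplete $G\pp$-stable full subcategory of
$\CC$ that contains the $\Iw$-equivariant objects.
\end{cor}

\begin{proof}
For a Moy-Prasad subgroup $K_{x,r+}$ with $r>0$, let
$\delta^\circ_{x,r}\in\bD$ be the idempotent that corresponds to the
semistable characters of $K_{x,r}/K_{x,r+}$. By \cite{RY}, Sect.~2, a
$G\pp$-category is zero if it is killed by $\delta_{\Iw^0}$ and by all
$\delta^\circ_{x,r}$. By \cite{Y1}, Sect.~4, each $\delta^\circ_{x,r}$
kills the $\hg_\crit$-modules supported on opers of slope zero. An oper has
the same slope as its local system \cite{CK}. Now
$\Gamma(e\star\delta^\circ_{x,r})$ is fixed by $\delta^\circ_{x,r}$, and by
\eqref{formula} its cohomology is supported in slope zero. So it vanishes,
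and $e\star\delta^\circ_{x,r}=0$.

D-modules on the torus $H=\Iw/\Iw^0$ are quasi-coherent sheaves on
$\mathfrak h^*/X^*(H)$. Let $\delta'\to\delta_{\Iw^0}\to\delta''$ be the
triangle of local cohomology at the point $0$. Then $\delta'$ is generated
by $\delta_\Iw$ under colimits and shifts. The global sections of
$\delta_\Iw$, $\delta'$ and $\delta''$ are filtered by families of Verma
modules. On such a family the center acts through opers with regular
singularity, whose residue is given by the highest weight (\cite{FG1},
Sect.~7). The oper is unipotent exactly when this weight lies in $X^*(H)$.
By \eqref{formula}, $e$ fixes $\delta_\Iw$ and $\delta'$ and kills
$\delta''$.

Therefore the subcategory in the statement lies in $\CC_\un$, and the
quotient is killed by $\delta_{\Iw^0}$ and by all $\delta^\circ_{x,r}$.
\end{proof}

Beilinson suggested that the $\hg_\kappa$-modules with unipotent parameter
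should be the ones that come from the affine flag variety
$\on{Fl}=G\pp/\Iw$; see \cite{Bei}, Remark~(ii), and the Introduction to
\cite{FG3}. We obtain the following form of this statement.

\begin{cor}
Let $G$ be simply connected and $\kappa$ integral. The unipotent part of
the DG category of $\hg_\kappa$-modules is generated under colimits by the
complexes $\Gamma(\on{Fl},\CF\otimes\CL)$, where $\CF$ is a complex of
D-modules and $\CL$ is an equivariant line bundle of level $\kappa$.
\end{cor}

\begin{proof}
The $\Iw$-equivariant objects are generated by Verma modules with integral
highest weights. The above complexes are the convolutions of D-modules on
$\on{Fl}$ with these Verma modules. Apply Corollary~\ref{unip}.
\end{proof}

\section{Modules with several singular points}\label{several}

\ssec{Definitions}
For a finite set $I$, put $X^I=\Spec\C[z_i]_{i\in I}$ and
$f_I=\prod_i(t-z_i)$. For an $\CO(X^I)$-algebra $R$, let $O_{I,R}$ be the
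$tf_I$-adic completion of $R[t]$, and let $F_{I,R}=O_{I,R}[1/tf_I]$. We
omit $R$ if $R=\CO(X^I)$. The sum of residues defines the central extension
$\hg'_I$ of $\fg'\otimes F_I$ of critical level. For $r\geq1$ let $K_{r,I}$
be the kernel of $G'(O_I)\to G'(O_I/t^r)$. This is a pro-smooth group
scheme over $X^I$ with connected fibers.

For a $\hg'_I$-module $M$, let $M^{(r)}$ be its largest
$K_{r,I}$-integrable submodule. Let $\CM^\circ_I$ be the abelian category
of modules with $M=\bigcup_rM^{(r)}$. Thus the modules are spherical at the
points $z_i\neq0$ and arbitrary at the origin. Let $\CM_I$ be the category
of such modules with a compatible flat connection along $X^I$. Omitting the
origin from the definition, we get the category $\KL_I$ of spherical
modules with connection. We use three exact operations.

\begin{itemize}
\item[(a)] Induction $M\mapsto D_{X^I}\otimes M$, from $\CM^\circ_I$ to
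$\CM_I$.
\item[(b)] Put $I_+=I\sqcup\{*\}$ and $z_*=0$. A pointed surjection
$\alpha:I_+\to J_+$ defines a diagonal embedding $\Delta_\alpha:X^J\to X^I$
and a D-module direct image $\Delta_{\alpha*}:\CM_J\to\CM_I$.
\item[(c)] For $L\in\KL_J$ and $M\in\CM_I$, let
$L\odot M\in\CM_{J\sqcup I}$ be the external product with all $z_j-z_i$
inverted, where $j\in J$ and $i\in I_+$.
\end{itemize}

\begin{lem}\label{torsion free}
Every object of $\CM^\circ_I$ is a quotient of one that is torsion-free
over $\CO(X^I)$.
\end{lem}

\begin{proof}
A representation $E$ of $K=K_{r,I}$ embeds into $E\otimes\CO(K)$, which is
a quotient of a sum of copies of $\CO(K)$. The preimage of $E$ in this sum
is torsion-free. So is the $\hg'_I$-module induced from it, by the PBW
theorem.
\end{proof}

\ssec{The action of the center}
Let $\Op_I$ be the ind-scheme over $X^I$ whose $R$-points are opers with
coefficients $v_a\in F_{I,R}$. By the factorizable form of the
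Feigin-Frenkel theorem \cite{CM,A+}, the center of the left copy of
$\hg_\crit$ makes every object of $\CM^\circ_I$ a sheaf on $\Op_I$. This
structure is compatible with connections, diagonals and external products.

Let $\CY_I\subset\Op_I$ be the subfunctor of opers whose local system
extends from $\Spec F_{I,R}$ to $\Spec O_{I,R}[1/t]$.

\begin{prop}\label{support}
{\em(1)} The extension is unique, and $\CY_I$ is a filtered union of closed
subschemes of $\Op_I$.

{\em(2)} Every object of $\CM^\circ_I$ is a sheaf on $\CY_I$.
\end{prop}

\begin{proof}
(1) For $J\subset I$, let $U_J\subset X^I$ be the locus where $z_j\neq z_i$
for all $j\in J$ and $i\in I_+\setminus J$. Over $U_J$, consider opers
together with a modification of the bundle along $f_J=0$ on which the
connection is regular. They form a closed sub-ind-scheme $\CZ_J$ in the
product of $\Op_I$ and the Beilinson-Drinfeld Grassmannian of $\cG$.

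The projection $\CZ_J\to\Op_I|_{U_J}$ is a monomorphism. Indeed, let $E$ be
a vector bundle with a regular connection. The map
$\nabla:f_J^{-n}E/E\to f_J^{-n-1}E/E$ of finite projective $R$-modules is
injective on all fibers, hence injective. So horizontal meromorphic
sections of $E$ have no poles. Apply this to homomorphisms between the
bundles associated with two modifications. As the Grassmannian is
ind-proper, $\CZ_J$ is a filtered union of closed subschemes of
$\Op_I|_{U_J}$.

The divisors $f_J=0$ over the various $U_J$ form an open cover of the
divisor $f_I=0$ in $\Spec O_{I,R}[1/t]$. By Beauville-Laszlo gluing, an
$R$-point lies in $\CY_I$ if and only if its restriction to each $U_J$ lies
in $\CZ_J$, and the extension is then unique. This condition passes to
scheme-theoretic images and to finite unions.

(2) By Lemma~\ref{torsion free} we may assume that the module is finitely
generated and torsion-free. Its support $S\subset\Op_I$ is then a closed
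subscheme whose algebra of functions is torsion-free. So the open part
$S^\circ$ where the $z_i$ are distinct and non-zero is schematically dense.

By \cite{FG2}, Corollary~1.11, the center acts on any $G[[t]]$-integrable
module through the ind-scheme of opers that are trivial as local systems.
(This is stated for the adjoint form of $\cG$. The components that occur
are indexed by weights of $G$, so the trivializing modification lies in the
affine Grassmannian of $\cG$.) Hence $S^\circ$ maps to $\CY_I$, and by (1)
so does $S$.
\end{proof}

Restricting the extension along $O_{I,R}[1/t]\to R\pp$, we obtain a map
\begin{equation}\label{to LS}
\CY_I\to\LS.
\end{equation}
By uniqueness, these maps have the following mutually compatible
properties.
\begin{itemize}
\item[(a$'$)] They are invariant under infinitesimal motions of the $z_i$.
\item[(b$'$)] They commute with the embeddings $\CY_J\to\CY_I$ over the
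$\Delta_\alpha$.
\item[(c$'$)] Where all $z_j-z_i$ with $j\in J$ and $i\in I_+$ are
invertible, the map $\CY_{J\sqcup I}\to\LS$ factors through $\CY_I$.
\end{itemize}
Over the formal neighborhood of $0\in X^I$, the space $\CY_I$ is the
constant family with fiber $\Op$, and \eqref{to LS} is $\pi$.

\ssec{The category $\CB$}
Let $\CM$ be the abelian category of collections $M_I\in\CM_I$ with maps
$\Delta_{\alpha*}M_J\to M_I$, compatible with composition. Define $\KL$ in
the same way, using surjections of finite sets. The functor $M\mapsto M_I$
has an exact left adjoint $e_I$, given by
$$(e_IM)_J=\bigoplus_{\alpha:J_+\to I_+}\Delta_{\alpha*}M.$$
As in \cite{BD}, Sect.~3.4.10, the formula
$$(L\otimes M)_I=\bigoplus_{I=J\sqcup J'}L_J\odot M_{J'}$$
makes $\KL$ a symmetric monoidal category and $\CM$ a module over it. This
product is exact, and $e_JL\otimes e_IM=e_{J\sqcup I}(L\odot M)$.

Write $\ul V=e_{\{1\}}V$ for $V\in\KL_{\{1\}}$, and $\ul N=e_\emptyset N$
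for $N\in\CM_\emptyset$. Thus $\ul N_I=\delta_I\otimes N$, where $\delta_I$
is the delta function at $0\in X^I$. The chiral bracket makes $\ul\fD$ a
Lie algebra in $\KL$. We define $\CB$ to be the category of Lie modules
over $\ul\fD$ in $\CM$. It is a Grothendieck abelian category.

Let $\CA^+\subset\CB$ be the full subcategory of objects of the form
$\ul N$. It is closed under kernels, cokernels and extensions. Such an
object is a discrete $\hg'$-module $N$ with a map
$\fD\odot N\to\delta_{\{1\}}\otimes N$ satisfying the Jacobi identity,
that is, with a compatible system of vertex operators. The vacuum vector
acts by an idempotent. On its image we get a $\fD$-module whose currents
give the $\hg'$-action, and on its kernel all vertex operators vanish.
Hence $\CA^+=\CA\times\CM_\emptyset$.

\begin{thm}\label{ext}
The functor $D^+(\CA)\to D^+(\CB)$ is fully faithful. Its image consists of
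the complexes with cohomology in $\CA$.
\end{thm}

\section{Proof of the main theorem}\label{proof}

We first make $\CQ$ act on a version of the derived category of $\CB$. We
then show that $\CQ^\flat$ preserves $\fD$-modules and commutes with the
loop group. Finally, we pass from $\CQ^\flat$ to $\CQ$. When we form
Ind-categories, we tacitly bound the cardinality of objects.

\ssec{Enrichment over $\LS$}
Let $\CP$ be a small linear category. An \emph{enrichment} of $\CP$
consists of an affine scheme $S_P\to\LS$ for each object $P$, and a
structure of sheaf on $S_P\times_\LS S_Q$ on each $\Hom(P,Q)$. The identity
of $P$ must be supported on the diagonal, and composition must define maps
of sheaves
$$\Hom(P,Q)\otimes_{\CO(S_Q)}\Hom(Q,R)\to\Hom(P,R).$$
Let $\CZ\to\LS$ be ind-affine. A \emph{$\CZ$-valued functor} is a linear
functor $\psi$ on $\CP$ such that each $\psi(P)$ is a sheaf on
$\CZ\times_\LS S_P$, with the same compatibility.

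Let $D(\CP)$ be the derived category of contravariant linear functors from
$\CP$ to vector spaces, and write $h_P=\Hom(-,P)$.

\begin{lem}\label{enriched}
An enrichment defines an action of $\CQ$ on $D(\CP)$. A $\CZ$-valued
functor $\psi$ extends to a continuous $\CQ$-linear functor
$\Psi:D(\CP)\to\Sh(\CZ)$ with $\Psi(h_P)=\psi(P)$. These constructions are
functorial in $\CP$ and $\psi$.
\end{lem}

\begin{proof}
Put $S=\bigsqcup S_P$. The category $\Sh(S\times_\LS S)$ is monoidal under
convolution, and acts on $\QCoh(S)$ by $\CQ$-linear functors. For affine
correspondences over $\LS$ these structures are given by base change and
the projection formula, and we pass to the colimit. Convolution is right
t-exact, so the inclusion of the heart is lax monoidal. Hence the sheaves
$\Hom(P,Q)$ form an algebra in the DG category $\Sh(S\times_\LS S)$. Its
category of modules in $\QCoh(S)$ is $D(\CP)$, which is therefore a module
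over $\CQ$. In the same way $\psi$ is a module over this algebra in
$\Sh(\CZ\times_\LS S)$, and $\Psi$ is the relative tensor product with it.
\end{proof}

\ssec{Generators of $\CB$}\label{generators}
Let $S\to\LS$ be affine. An \emph{$S$-structure} on $M\in\CM^\circ_I$ is a
structure of sheaf on $\CY_I\times_\LS S$ that extends the action of the
center and commutes with $\hg'_I$. If $K$ is a sheaf on $S\times_\LS S'$,
then $M\otimes_{\CO(S)}K$ has an $S'$-structure.

By (a$'$), (b$'$) and (c$'$), the operations (a), (b) and (c) carry
$S$-structures to $S$-structures. They do so functorially in $M$ and $L$,
compatibly with their compositions and with $-\otimes_{\CO(S)}K$. The
forgetful functor $\CB\to\prod_I\CM^\circ_I$ has the left adjoint
$$F(M)=U(\ul\fD)\otimes e_I(D_{X^I}\otimes M),\qquad M\in\CM^\circ_I.$$
The resulting monad is composed of the three operations, and the product on
the enveloping algebra $U(\ul\fD)$ is a morphism in $\KL$. Therefore the
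monad lifts to objects with $S$-structure, compatibly with
$-\otimes_{\CO(S)}K$.

Let $\CP$ be the following category. An object $P$ consists of a finitely
generated $A_P\in\CM^\circ_I$ and a closed subscheme $S_P\subset\CY_I$ on
which it is supported. Such a subscheme exists by
Proposition~\ref{support}. The morphisms are
$$\Hom(P,Q)=\Hom_\CB(FA_P,FA_Q)=\Hom_{\CM^\circ_I}(A_P,(FA_Q)_I).$$
The module $A_Q$ has a tautological $S_Q$-structure, so $FA_Q$ has one as
well. Since $A_P$ is finitely generated, $\Hom(P,Q)$ is a sheaf on
$S_P\times_\LS S_Q$. The evaluation map
$A_P\otimes_{\CO(S_P)}\Hom(P,Q)\to FA_Q$ respects $S_Q$-structures. By the
previous paragraph, so does
$$FA_P\otimes_{\CO(S_P)}\Hom(P,Q)\to FA_Q.$$
It follows that $\CP$ is enriched, and that $\psi_I(B)=B_I$ restricts to a
$\CY_I$-valued functor on $\CP$.

Let $\fz\subset\fD$ be the center of the left vacuum module. Then
$\psi_\fz(B)=\fz\odot B_\emptyset$ is likewise a $\CY_{\{1\}}$-valued
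functor. The structure maps $\psi_\emptyset\to\psi_I$ and the action map
$\psi_\fz\to\psi_{\{1\}}$ respect $S$-structures. So they extend to
$\CQ$-linear natural transformations.

\begin{lem}
The functors $\Psi_I$ and $\Psi_\fz$ are t-exact. For $B\in\CB$ they take
$h_B$ to $\psi_I(B)$ and $\psi_\fz(B)$.
\end{lem}

\begin{proof}
In each case $\psi(B)=\phi(B_J)$, where $\phi$ is an exact functor on
$\CM^\circ_J$ commuting with direct sums. Let $\CP_J\subset\CM^\circ_J$
consist of the finitely generated objects, and let $L\phi$ be the
continuous extension of $\phi$ to $D(\CP_J)$. For any $M\in\CM^\circ_J$ the
functor $h_M$ is a filtered union of representable functors, so
$L\phi(h_M)=\phi(M)$. Hence $\Psi$ is restriction to $\CP_J$ followed by
$L\phi$, as the two agree on each $h_P$.

A finitely presented functor on $\CP_J$ has a resolution
$h_M\to h_{A'}\to h_A$ with $M=\ker(A'\to A)$. Since $\phi$ is exact,
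$L\phi$ takes it to the heart. Now pass to filtered colimits.
\end{proof}

Let $\widetilde D$ be the quotient of $D(\CP)$ by $\bigcap_I\ker\Psi_I$. It
inherits the action of $\CQ$. By the Gabriel-Popescu theorem, $B\mapsto h_B$
is fully faithful and has an exact left adjoint. This adjoint kills a
bounded below complex if and only if all $\Psi_I$ do. If $\CJ$ is a bounded
below complex of injectives in $\CB$, then $h_\CJ$ is right orthogonal to
$\bigcap_I\ker\Psi_I$. Thus $D^+(\CB)$ is identified with the full
subcategory of those $M\in\widetilde D$ for which the $\Psi_I(M)$ are
bounded below uniformly in $I$. By Theorem~\ref{ext}, $\bD^+$ is also a
full subcategory of $\widetilde D$, and $\Psi_\emptyset$ restricts to
$\Gamma$ on it.

Let $\bD^\flat\subset\bD^+$ consist of the complexes all of whose
cohomologies are set-theoretically supported on one closed subscheme of
$\Op$. It contains the left $K_r$-equivariant objects of $\bD^+$, and in
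particular all compact objects.

\begin{prop}\label{stable}
The action of $\CQ^\flat$ on $\widetilde D$ preserves $\bD^\flat$.
\end{prop}

\begin{proof}
Let $\CE\in\CQ^\flat$, $N\in\bD^\flat$ and $M=\CE\otimes\ul N$. The
components of $\ul N$ are supported over $0\in X^I$, so
$$\Psi_I(M)=\delta_I\otimes(\pi^*\CE\otimes\Gamma(N)).$$
These complexes are bounded below uniformly in $I$, so $M\in D^+(\CB)$.
The map $\Psi_\emptyset(M)\to\Psi_I(M)$ is the obvious inclusion. By
Kashiwara's lemma, each $H^j(M)$ lies in $\CA^+$. The condition on supports
is clear.

It remains to see that the vacuum acts on $H^j(M)$ as the identity. We may
assume $N\in\CA$. It is enough to show that the action map
$\Psi_\fz(M)\to\Psi_{\{1\}}(M)$ is surjective on cohomology. This map is
the tensor product of $\CE$ with
$$a:\fz\odot N\to\delta_{\{1\}}\otimes N.$$
Both sides are sheaves on the ind-scheme $\CY'\subset\CY_{\{1\}}$ of opers
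with coefficients in $O_{\{1\},R}[1/t]$. On $\CY'$ the map \eqref{to LS} is
$\pi\circ q$, where $q:\CY'\to\Op$ is expansion at $t=0$. Hence
$q_*(\CE\otimes a)=\pi^*\CE\otimes q_*a$. The map $q_*a$ has the
$\CO(\Op)$-linear section $z^{-k}n\mapsto z^{-k}|0\rangle\otimes n$, and
this proves surjectivity.
\end{proof}

\ssec{Passage to $\bD$}\label{passage}
For $\CE\in\CQ^\flat$, let $\Phi(\CE)$ be the continuous endofunctor of
$\bD$ that agrees with $\CE\otimes-$ on compact objects. The two functors
agree on all of $\bD^\flat$. Indeed, applying $\Gamma$ shows that
$\CE\otimes-$ commutes with filtered colimits in which the supports and the
lower bounds are uniform. Every object of $\bD^\flat$ is obtained from
finitely generated modules by shifts, extensions and such colimits.

It follows that the kernel of the localization $\Ind(\bD^\flat)\to\bD$ is
stable under $\CQ^\flat$. So the functors $\Phi(\CE)$ form an action of
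$\CQ^\flat$ on $\bD$, for which $\Gamma$ is linear.

\ssec{Equivariance}
Let $G'_\pol=G'[t,t^{-1}]$. This is a formally smooth group ind-scheme of
ind-finite type. We claim that its strong action on $\bD$ commutes with
$\CQ^\flat$.

Let $T$ be an affine scheme of finite type. Repeat
Sects.~\ref{generators}--\ref{passage} for the category $\CB_T$ of
$\CO(T)$-modules in $\CB$, with $\LS$ replaced by $\LS\times T$.
Theorem~\ref{ext} still holds, because
$\Ext_{\CB_T}(M\otimes\CO(T),N)=\Ext_\CB(M,N)$ and likewise for $\CA$. We
obtain a $\QCoh(T)$-linear action of $\CQ^\flat$ on $\bD\otimes\QCoh(T)$.
The enriched categories $\CP_T$ carry three further structures.

First, a map $T'\to T$ gives a base change functor $\CP_T\to\CP_{T'}$.
Restriction along it induces the direct image
$\bD\otimes\QCoh(T')\to\bD\otimes\QCoh(T)$.

Second, $g\in G'_\pol(T)$ acts on each $\hg'_I\otimes\CO(T)$ by
conjugation. This action is horizontal, fixes the center, and preserves the
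system of subgroups $K_{r,I}$ up to cofinality. Since $g$ is regular away
from the origin, it also acts on $\fD$ over $z\neq0$. Twisting by $g$ is
therefore an automorphism of $\CB_T$ that preserves $S$-structures. It
induces an enriched automorphism of $\CP_T$.

Third, suppose that $g$ is trivial on $T_{\rm red}$. A lift of $g$ to the
formal group of $\hg'$ then acts on all modules, and identifies twisting by
$g$ with the identity. This identification is enriched, since
$S$-structures commute with $\hg'_I$. Changing the lift multiplies it by a
scalar from $\CO(T)$, as the level prescribes.

These are data on ordinary categories. They satisfy the evident cocycle
conditions and commute with the functors $\psi_I$. On $\fD$-modules they
are the data that define the twisted action of $(G'_\pol)_{\rm dR}$. The
claim now follows from the functoriality in Lemma~\ref{enriched}. We obtain
a monoidal functor from $\CQ^\flat$ to $\End(\bD)^{G'_\pol}$, where the
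group acts on $\End(\bD)$ by conjugation, at level zero.

\begin{lem}
For any category $\CC$ with a strong action of $G'\pp$ at level zero, the
functor $\CC^{G'\pp}\to\CC^{G'_\pol}$ is an equivalence.
\end{lem}

\begin{proof}
It suffices to show that the $G'_\pol$-coinvariants of D-modules on $G'\pp$
are $\Vect$. Passing to a colimit, we may replace $G'\pp$ by
$K'_r\backslash G'\pp$, where $K'_r=K_r\times K_r$ and $r\geq1$.

The group $G'_\pol$ acts transitively on this ind-scheme, locally in the
\'etale topology. This holds because $G'$-bundles on the affine line are
\'etale-locally trivial \cite{DS}, and $G'[t]$ surjects onto
$G'[[t]]/K'_r$. The stabilizer is $G'[t]\cap K'_r$, which is contracted to
a point by $g(t)\mapsto g(at)$, $a\in\mathbb A^1$. So its invariants and
coinvariants on a category with trivial action are that category itself.
\end{proof}

Thus we have a monoidal functor $\Phi:\CQ^\flat\to Z(\bD)$. Call a filtered
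system in $\CQ^\flat$ \emph{bounded} if on each $t^{-m}\cg[[t]]dt$ the
Tor-dimensions of its terms are eventually bounded by a constant. The
following is proved in Sect.~\ref{parahoric}.

\begin{prop}\label{dense}
The category $\CQ$ is compactly generated, and its compact objects lie in
$\CQ^\flat$. They generate $\CQ^\flat$ under cones, retracts and colimits
of bounded systems.
\end{prop}

\ssec{End of the proof}
The functor $\Phi$ commutes with colimits of bounded systems. To see this,
evaluate on a compact object of $\bD$, note that the result is eventually
bounded below uniformly, and apply $\Gamma$.

Let $\Phi':\CQ\to Z(\bD)$ be the continuous functor that agrees with $\Phi$
on compact objects. By Proposition~\ref{dense}, the natural map
$\Phi'|_{\CQ^\flat}\to\Phi$ is an isomorphism. Hence the monoidal functor
$\Ind(\CQ^\flat)\to Z(\bD)$ factors through the monoidal localization
$\Ind(\CQ^\flat)\to\CQ$. The linear structure on $\Gamma$ descends along
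the same localization. This proves Theorem~\ref{main}, modulo
Theorem~\ref{ext} and the results of the Appendix. \qed

\section{Proof of Theorem~\ref{ext}}\label{proof ext}

\ssec{A criterion}
Fix $N\in\CA$ and an injective resolution $\CJ$ of $\ul N$ in $\CB$. The
functors $U(\ul\fD)\otimes-$ and $e_I$ are exact. So the terms of $\CJ$ are
injective in $\CM$, and those of $\CJ_I$ are injective in $\CM_I$.

In this section an \emph{algebra} is a complex $V$ in $\KL_{\{1\}}$, in
degrees $\leq0$, with a Lie bracket on $\ul V$ and a homomorphism to $\fD$.
We do not require a unit. A \emph{module} is a complex $P$ of discrete
$\hg'$-modules, in degrees $\leq0$, with an action of $\ul V$ on $\ul P$.
Consider the Chevalley complex
$$C(V,P)=\prod_{p\geq0}\Hom_\CM(\Lambda^p\ul V\otimes\ul P,\CJ)[-p].$$
It has three non-negative gradings: by $p$, by the internal degree, and by
the degree in $\CJ$. It preserves quasi-isomorphisms in $V$ and in $P$.

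A \emph{cyclic} module is one with a chosen vector of degree $0$ that
generates it under $V$ and $\hg'$. Cyclic modules form a cofiltered system.
Call $V$ \emph{good} if
$$\varinjlim_{P\text{ cyclic}}H^nC(V,P)=0\qquad\text{for }n>0.$$
It suffices to show that $\fD$ is good. Indeed, $C(\fD,P)$ computes
$\Ext_\CB(P,N)$. So for $M\in\CA$ and $n>0$, any class in $\Ext^n_\CB(M,N)$
will then vanish on a sum of cyclic modules that surjects onto $M$, and
hence on its summand lying in $\CA$. This implies
$\Ext_\CA(M,N)=\Ext_\CB(M,N)$, and the theorem follows by d\'evissage.

Let $V^\#$ denote $V$ with the zero differential.

\begin{lem}\label{good}
{\em(1)} If $V^\#$ is good, then so is $V$.

{\em(2)} Let $V'\to V$ be a quasi-isomorphism. Suppose that the map between
the systems of cyclic modules induces an isomorphism of pro-vector spaces
$\{H^q(P')\}\to\{H^q(P)\}$ for each $q$. If $V'$ is good, then so is $V$.
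\end{lem}

\begin{proof}
(1) The modules $P^\#$ are cofinal among the cyclic $V^\#$-modules. Indeed,
a cyclic $V^\#$-module $P_0$ is a quotient of the submodule generated by
the same vector in the coinduced DG module $P_0\oplus P_0[1]$. Now use the
spectral sequence of the filtration by the internal degree. It is finite in
each total degree, so it commutes with the colimit.

(2) We have $C(V,P)\simeq C(V',P)$. Compare the colimits of $C(V',P)$ and
$C(V',P')$ using the first quadrant spectral sequences of the canonical
filtrations of $P$ and $P'$.
\end{proof}

Let $A$ be a non-unital commutative DG algebra in degrees $\leq0$ with an
action of $G'$, and let $JA$ be its algebra of jets. Then
$$V(A)=\Ind_{\fg'[[t]]}^{\hg'}JA$$
carries a chiral bracket. Its modules are discrete $\hg'$-modules with a
compatible discrete action of the functions on the loop space of
$\Spec(\C\oplus A)$.

\begin{prop}\label{free}
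Let $W$ be a graded representation of $G'$ in degrees $\leq0$,
finite-dimensional in each degree. Then $V(\Sym^{>0}W)$, with any
homomorphism to $\fD$, is good.
\end{prop}

Let us deduce the theorem from this proposition.

\ssec{Resolving $\fD$}
Let $U$ be the enveloping vertex algebra, at level zero, of the acyclic DG
Lie algebra $\fg[1]\to\fg$. Put $\fD_1=\fD\otimes U$, and add the currents
of $U$ to the right currents of $\fD$. The augmentation $\fD_1\to\fD$ is a
quasi-isomorphism of algebras. A cofinal system of cyclic $U$-modules is
obtained by induction from the acyclic subalgebras
$(\fg[1]\to\fg)\otimes t^s\C[[t]]$. By the PBW theorem these modules are
quasi-isomorphic to $\C$. So Lemma~\ref{good}(2) applies, and by
Lemma~\ref{good}(1) it suffices to treat $\fD_1^\#$.

In $\fD_1^\#$ the left currents, the new right currents, the jets of
functions on $G$ and the odd generators satisfy no relations beyond their
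operator products and those of the jet algebra. In other words,
$$\fD_1^\#=V(A),\qquad A=\CO(G)\otimes\Sym(\fg[1]).$$
Regard $A$ as a non-unital algebra, and choose a $G'$-equivariant Tate
resolution $A'=(\Sym^{>0}W,d)\to A$ with $W$ as in
Proposition~\ref{free}. Since $G$ is smooth, $JA'\to JA$ is a
quasi-isomorphism, and so is $V(A')\to V(A)$.

For both algebras, a cofinal system of cyclic modules is given by
$\Ind_{\Lie K'_r}^{\hg'}\CO(Y)$. Here $Y$ runs through the closed DG
subschemes of the loop space that are defined by bounding the poles of the
generators. For $A'$ these $Y$ represent the derived loop space of
$\Spec(\C\oplus A)$ on truncated DG algebras, because $A'$ is semi-free.
That space is the disjoint union of a point and the product of the derived
loop group $G\pp$ with a linear factor. The derived loop group is classical
by \cite{GR1}, Theorem~9.3.5. So the schemes $Y$ for $A$ represent the same
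functor, and the two systems $\{H^q\CO(Y)\}$ are pro-isomorphic.

By Lemma~\ref{good}(2) it now suffices to treat $V(A')$. This algebra is
good by Lemma~\ref{good}(1) and Proposition~\ref{free}. \qed

\ssec{Proof of Proposition~\ref{free}}
Write $V=V(\Sym^{>0}W)$. For $r\geq1$ and a sequence of integers $c=(c_q)$,
put
$$\overline W=\bigoplus_qW^q\pp/t^{c_q}W^q[[t]],\qquad
P=\Ind_{\Lie K'_r}^{\hg'}\Sym\overline W.$$
These modules are cofinal among the cyclic ones. Let $\CL$ be the D-module
on the line induced from the $\CO$-module $\bigoplus_qz^{c_q}W^q[z]$. It is
$\CO$-flat. Away from $0$ it is the linear part of $J\Sym^{>0}W$, and its
fiber at $0$ is $\overline W$. Writing $n$ for $\{1,\dots,n\}$, let
$$Q_n=\Ind_{\Lie K_{r,n}}^{\hg'_n}\CL^{\boxtimes n}\in\CM_n.$$

The chain complex $\Lambda^\bullet\ul V\otimes\ul P$ is graded by the
polynomial degree in $W$. This gives a complete decreasing filtration on
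$C(V,P)$. The part of the differential that involves the action on $\CJ$
vanishes on the associated graded. We claim that, functorially in $(r,c)$,
\begin{equation}\label{graded}
\on{gr}^nC(V,P)\simeq
R\Hom_{\CM_n}(Q_n,\delta_n\otimes N)^{\rm sign}[-n].
\end{equation}

First, $\Delta_{\alpha*}$ induces isomorphisms on Ext groups. It is enough
to check this for a hyperplane $y=0$. By Lemma~\ref{torsion free} and the
exactness of $D_{X^I}\otimes-$, the function $y$ acts surjectively on the
injective objects of $\CM_I$. So the derived right adjoint of
$\Delta_{\alpha*}$ is computed by the complex $M\xrightarrow{y}M$, and
Kashiwara's lemma applies.

Next, take the Cousin resolution of $\CL^{\boxtimes n}$ for the
stratification of $X^n$ by the hyperplanes $z_i=z_j$ and $z_i=0$. After
induction we get a resolution of $Q_n$. Its terms are indexed by the
pointed quotients $\alpha:n_+\to T_+$. The term $\Delta_{\alpha*}R_\alpha$
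sits in degree $n-|T|$, where
$$R_\alpha=\Bigl(\bigodot_{s\in T}\Ind\CL^{\otimes\alpha^{-1}(s)}\Bigr)
\odot\Ind\overline W^{\otimes(\alpha^{-1}(*)\setminus *)}.$$
Apply $e_n$, and then the natural maps
$e_n\Delta_{\alpha*}R_\alpha\to e_TR_\alpha$. By the previous paragraph,
these maps induce isomorphisms on $R\Hom_\CM(-,\ul N)$.

Now take the sign component for the symmetric group. Local cohomology is
twisted by the determinant of the normal bundle. So we obtain symmetric
powers within each fiber of $\alpha$, and exterior powers over $T$. The
terms are therefore those of $\Lambda^\bullet\ul V\otimes\ul P$ in
polynomial degree $n$. The differentials also agree, since the chiral
bracket of the commutative algebra $\Sym\CL$ and its action on the fiber at
$0$ are, by definition, the residue maps. This proves \eqref{graded}.

By \eqref{graded}, $\on{gr}^n$ has no cohomology in degrees less than $n$.
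So the spectral sequence is finite in each degree, and we may pass to the
colimit over $(r,c)$ term by term.

Fix an internal degree. Then $Q_n=D_{X^n}\otimes\Ind E$, where $E$ is a
representation of $K_{r,n}$ that is free of finite rank over $\CO(X^n)$.
Hence $\Hom(Q_n,\CJ_n)=\Hom_{K_{r,n}}(E,\CJ_n^{(r)})$. The terms of
$\CJ_n^{(r)}$ are injective $K_{r,n}$-modules, because induction is exact.
So this complex is quasi-isomorphic to the complex of group cochains
$$E^*\otimes\CO(K_{r,n})^{\otimes\bullet}\otimes\CJ_n^{(r)}.$$
In the colimit over $r$ we may replace $\CJ_n^{(r)}$ by $\CJ_n$, and then
by $\delta_n\otimes N$.

For $n=0$ the result is $N$ in degree $0$, since
$\varinjlim\CO(K'_r)=\C$. For $n>0$ the $z_i$ act locally nilpotently on
the result. Raising all $c_q$ by one acts as multiplication by
$z_1\cdots z_n$, so the colimit over $c$ is zero. \qed

\section{Appendix: sheaves on the stack of local systems}

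\ssec{Proof of Lemma~\ref{descent}}\label{proof descent}
Embed $\cG$ into $GL_m$ as the stabilizer of finitely many tensors. Our
bundle gives a projective $R\pp$-module. Its lattices form an ind-proper
ind-algebraic space of ind-finite presentation over $R$, see \cite{Dr},
Sect.~3. Extensions of the $\cG$-bundle to the disc are cut out in it by
finitely presented closed conditions. Over an algebraically closed field
$k$, every $\cG$-bundle on $\Spec k\pp$ is trivial. By compactness of the
constructible topology, the bundle therefore extends over some proper
surjective $S'\to\Spec R$ of finite presentation. By Chow's lemma we may
take $S'$ to be a scheme.

The map $S'\to\Spec R$ is pulled back from a proper surjection of schemes
of finite type. Such a surjection is descendable (\cite{BS},
Proposition~11.25), so every derived base change of it satisfies descent
for $\QCoh$. On $S'$ the bundle is \'etale-locally trivial. Since $\cG$ is
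smooth, the same holds on the derived pullback. Thus the sieve contains a
cover of universal descent. \qed

\ssec{Charts}
Let $P\subset\cG\pp$ be a standard parahoric subgroup with Lie algebra
$\fp$, and let $r\geq0$. Put
$$C=C_{P,r}=t^{-r}\fp\,dt/t,\qquad p:\CX=C/P\to\LS,\qquad
d=(r+2)\dim\cG.$$
Let $\nabla$ be a field-valued point of $C$. The kernel of
$\nabla:t^a\fp\to t^aC$ has dimension at most $\dim\cG$. By the index
formula (\cite{De}, Ch.~II, \S6), the dimension of the cokernel minus that
of the kernel is $r\dim\cG$ minus the irregularity. So the snake lemma
gives
\begin{equation}\label{index}
\dim\ker\bigl(\nabla:t^a\fp/t^b\fp\to t^aC/t^bC\bigr)\leq d
\qquad\text{for all }a\leq b.
\end{equation}

\begin{lem}\label{chart}
{\em(1)} Perfect complexes are compact in $\QCoh(\CX)$ and generate it.

{\em(2)} An object of $\QCoh(\CX)$ of Tor-dimension $\leq a$ is a filtered
colimit of perfect complexes of Tor-dimension $\leq a$.

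{\em(3)} The functor $p^*$ has a left adjoint $p_!$, which satisfies base
change and the projection formula. It raises Tor-dimension by at most $d$.
\end{lem}

\begin{proof}
(1) The stack $\CX$ is the limit of the smooth stacks
$\CX_n=(C/t^nC)/(P/P_n)$, where $\Lie P_n=t^n\fp$. They have dimension $0$.
By \eqref{index} their stabilizers have dimension $\leq d$, so their
non-empty closed substacks have codimension $\leq d$. Every reduced closed
substack has a dense open part that is a smooth gerbe over an affine scheme
and has cohomological dimension $\leq d$. By Noetherian induction on
supports, $\CX_n$ has cohomological dimension $\leq2d$.

A sheaf on $\CX$ is a filtered colimit of sheaves pulled back from the
$\CX_n$, and group cochains commute with filtered colimits. So the same
bound holds for $\CX$. Since $\QCoh(\CX)$ is left complete, global sections
are continuous, and perfect complexes are compact. They generate because
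$\CO(P)$ is a union of finite-dimensional representations.

(2) We may assume $a=0$. Let $c\to\CF$ be a map with $c$ perfect and $\CF$
of Tor-dimension $\leq0$. Then $\tau^{>0}(c^\vee)\otimes\CF$ lies in
positive degrees. Also $\tau^{\leq0}(c^\vee)$ is perfect, because $\CO(C)$
is a polynomial algebra. So the map factors through the dual of
$\tau^{\leq0}(c^\vee)$, which has Tor-dimension $\leq0$. Now use (1).

(3) Let $S\to\Conn$ be affine. Then $S\times_\LS\CX$ is a derived zero
locus in $S\times\cG\pp/P$. It is a filtered colimit of DG schemes $Z$,
each cut out in $S\times Y$ by a section of a vector bundle, with $Y$
projective. For $q:Z\to S$, the functor $q^*$ has a left adjoint, given on
perfect complexes by $c\mapsto(q_*c^\vee)^\vee$. The colimit of these
adjoints commutes with base change and with tensor products, and defines
$p_!$. By \eqref{index}, the fibers of $q$ have tangent spaces of dimension
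$\leq d$. So $q_*$ has cohomological dimension $\leq d$. This gives the
estimate for perfect complexes, and (2) gives it in general.
\end{proof}

\ssec{Proof of Proposition~\ref{dense}}\label{parahoric}
The functors $p^*$ are jointly conservative. By Lemma~\ref{chart}, the
objects $p_!c$ with $c$ perfect are therefore compact generators of $\CQ$,
and they lie in $\CQ^\flat$. Let $\CQ'\subset\CQ^\flat$ be the subcategory
they generate under the operations in the proposition. By the same lemma,
$\CQ'$ contains $p_!\CF$ for every $\CF$ of finite Tor-dimension. Fix
$\CE\in\CQ^\flat$. We must show that $\CE\in\CQ'$.

Let $\CT_{P,r}\in\CQ$ be the fiberwise de Rham homology of $p$. Its
pullback to an affine $S\to\Conn$ is the de Rham direct image, along
$\cG\pp/P$, of the local cohomology of $\CO_S\boxtimes\omega$ with support
in $S\times_\LS\CX$. Filter it by the polyvector degree plus the order of
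the pole. This is the filtration by infinitesimal neighborhoods of
\cite{GR2}, Ch.~9. Its $k$-th graded piece is
$$p_!\Sym^k\bigl(\cg\pp/\fp\xrightarrow{\ \nabla\ }\Conn/C\bigr),$$
where the two terms are in degrees $-1$ and $0$. By \eqref{index}, this
two-term complex is a union of perfect subcomplexes whose fibers have
$\dim H^{-1}\leq d$. So all its symmetric powers have Tor-dimension
$\leq d$. By the projection formula, $\CE\otimes\CT_{P,r}\in\CQ'$.

Let $\CT_r$ be the colimit of the $\CT_{P,r}$ over the finite poset of
standard parahoric subgroups. Then $\CE\otimes\CT_r\in\CQ'$. Let $\nu$ be
the finite \'etale map to $\LS$ from the quotient of $\Conn$ by the neutral
component of $\cG\pp$. The trace maps give $\CT_r\to\nu_*\CO$. We claim
that this is an isomorphism over $S=C_{B,r}$, where $B\subset\cG\pp$ now
denotes the Iwahori subgroup.

Filter the flag varieties by Schubert cells. An element $w$ of the extended
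affine Weyl group contributes a cell to $\cG\pp/P$ if it is minimal in
$wW_P$. In that case $BwB/B\simeq BwP/P$, and
$$\on{Ad}_{w^{-1}}(\Lie B)\cap\fp\subset\Lie B.$$
So the loci of support for $B$ and for $P$ in $S\times BwB/B$ coincide.
Thus the contribution of $w$ is the same for all such $P$, and it is zero
for the others. Its colimit over $P$ is a fixed complex tensored with the
chains of the alcove relative to the union of the walls $s$ with $ws<w$.

Suppose that $w$ has positive length. In some simple factor these walls
form a non-empty proper subset of all walls, so the relative chains are
acyclic. Each $w$ of length zero contributes $\CO_S$, and there is one such
$w$ in each component of $\cG\pp$. This proves the claim.

Therefore $\CE\otimes\nu_*\CO=\varinjlim_r\CE\otimes\CT_r$. This system is
eventually constant on each $t^{-m}\cg[[t]]dt$, hence bounded. So
$\CE\otimes\nu_*\CO$ lies in $\CQ'$, and so does its retract $\CE$. \qed

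\end{document}
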